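\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\RiSt}{RiSt}
\DeclareMathOperator{\EFRF}{EFRF}

\title[The conjugacy problem in branch groups]{The conjugacy problem in branch groups: finite presentations and Turing degrees}
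\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented, just infinite, contracting branch group whose word problem is solvable in polynomial time and which embeds in no finitely generated group with solvable conjugacy problem.
We also prove that a finitely generated group embeds in a finitely generated branch group with solvable word problem if and only if it has solvable word problem and is effectively residually finite. In that case the embedding can be chosen to preserve both conjugacy and the Turing degree of the conjugacy problem.
Consequently, every recursively enumerable degree is the degree of the conjugacy problem of a branch group with solvable word problem.
These results strengthen both main theorems of Bishop and Schesler and answer a question of theirs.
\end{abstract}
\maketitle

\section{Introduction}

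\noindent A solution of the conjugacy problem in a group contains a solution of its word problem, and it is a classical task to find the classes of groups in which the converse fails.
For branch groups the early results were all positive.
Wilson and Zalesskii~\cite{WZ}, Leonov~\cite{Leonov} and Rozhkov~\cite{Rozhkov} solved the conjugacy problem in groups of Grigorchuk and of Gupta and Sidki, and Grigorchuk and Wilson~\cite{GW} treated a larger class of branch groups.
Negative results first appeared for automata groups.
\v{S}uni\'c and Ventura~\cite{SV} found automata groups with unsolvable conjugacy problem. Gillibert~\cite{Gillibert} and Bartholdi and Mitrofanov~\cite{BM} did the same for the order problem, the latter even for contracting groups.

Bartholdi, Grigorchuk and \v{S}uni\'k~\cite[Question~5]{BGS} asked whether the word problem and the conjugacy problem can differ in a branch group.
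Bishop and Schesler~\cite{BS} showed that they can: there is a finitely generated branch group with solvable word problem and unsolvable conjugacy problem.
Their example acts on a tree of unbounded valency and is given by a recursive presentation.
Our first result shows that the same phenomenon occurs, in a stronger form, among finitely presented contracting automata groups.

\begin{theoremx}\label{thm:A}
There is a finitely presented, just infinite, contracting, regular branch automata group $\Gamma$ with the following properties.
\begin{enumerate}
\item The word problem of $\Gamma$ is solvable in polynomial time.
\item Every finitely generated group that contains $\Gamma$ has unsolvable conjugacy problem. In particular, this applies to $\Gamma$ and to every group commensurable with $\Gamma$.
\end{enumerate}
\end{theoremx}

We know of no finitely presented branch group in the literature, so we build $\Gamma$ from scratch.
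It satisfies $\Gamma=\Gamma\wr_X\SL_n(\FF)$ with $X=\FF^n\setminus\{0\}$, and it is presented by the multiplication tables of finitely many finite subgroups.
These subgroups are arranged so that each of their relations is a section of a relation of one of them.
The reader should be aware that Theorem~\ref{thm:A} is incompatible with the assertion in~\cite{Bartholdi} that finitely generated, contracting, semi-fractal, regular branch groups are never finitely presented.
We have not traced the source of the discrepancy. Our proof of finite presentability is elementary, uses nothing from~\cite{Bartholdi}, and is given in full.

To prove (2) we let the return maps of certain elements of $\Gamma$ simulate a counter machine, an idea due to Bartholdi and Mitrofanov~\cite{BM}.
Obstructing all embeddings by means of element orders goes back to Macintyre. See Darbinyan~\cite{Darbinyan}, from whom we also take the use of recursively inseparable sets.

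Our second result concerns the embedding theorem behind the example in~\cite{BS}.
An embedding $G\to\Lambda$ is a \emph{Frattini embedding} if elements of $G$ that are conjugate in $\Lambda$ are already conjugate in $G$.
Following Rauzy~\cite{Rauzy}, a finitely generated group is \emph{effectively residually finite} ($\EFRF$) if some algorithm, given a non-trivial element, finds a homomorphism to a finite group that does not kill it.
Bishop and Schesler proved that every $\EFRF$ group $G$ with solvable word problem has a Frattini embedding into a finitely generated branch group with solvable word problem.
This bounds the conjugacy problem of the branch group from below.
We obtain the matching upper bound, and we show that the hypothesis on $G$ is necessary.

\begin{theoremx}\label{thm:B}
For a finitely generated group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ embeds in a finitely generated branch group with solvable word problem.
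\item $G$ is $\EFRF$ and has solvable word problem.
\item There is a Frattini embedding of $G$ into a finitely generated branch group $\Lambda$ with solvable word problem such that the conjugacy problems of $G$ and $\Lambda$ are Turing equivalent.
\end{enumerate}
\end{theoremx}

Rauzy~\cite[Theorem~2]{Rauzy} constructed a finitely generated residually finite group with solvable word problem that is not $\EFRF$.
By Theorem~\ref{thm:B} it embeds in no finitely generated branch group with solvable word problem, which answers~\cite[Question~1.1]{BS} in the negative.
We also obtain a counterpart for branch groups of the conjugacy version of Higman's embedding theorem, due to Olshanskii and Sapir~\cite{OS}.

\begin{corollary}\label{cor:solvable}
A finitely generated group has a Frattini embedding into a finitely generated branch group with solvable conjugacy problem if and only if it is $\EFRF$ and has solvable conjugacy problem.
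\end{corollary}

Finally, we determine exactly how hard the conjugacy problem of a branch group can be when its word problem is solvable.

\begin{corollary}\label{cor:degrees}
The Turing degrees of the conjugacy problems of finitely generated branch groups with solvable word problem are precisely the recursively enumerable degrees.
\end{corollary}

The two theorems rest on different constructions, and we have not been able to merge them.

\begin{question}
Can the group $\Lambda$ in Theorem~\ref{thm:B} be chosen finitely presented?
\end{question}

\subsection*{Notation}
We write $\N=\{1,2,\ldots\}$. Groups act on the left, and $g\sim h$ means that $g$ and $h$ are conjugate.

\section{Groups acting on rooted trees}

\subsection{Rooted trees and branch groups}
A sequence of finite alphabets $X_1,X_2,\ldots$ defines a rooted tree whose vertices are the words $x_1\cdots x_k$ with $x_i\in X_i$.
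The \emph{section} $g_v$ of an automorphism $g$ at a vertex $v$ is defined by $g(vw)=g(v)g_v(w)$, so that
\begin{equation}\label{eq:sections}
(gh)_v=g_{h(v)}h_v .
\end{equation}
We write $\pi(g)$ for the permutation that $g$ induces on $X_1$.
Permutations of $X_1$ are identified with \emph{rooted} automorphisms, that is, those whose sections at all letters are trivial.
For $x\in X_1$, we denote by $\sigma_x(g)$ the automorphism that fixes $X_1$, has section $g$ at $x$, and has trivial section at all other letters.

Let $G$ be a group of automorphisms, and let $\St(k)$ be its pointwise stabilizer of level $k$.
The \emph{rigid stabilizer} $\RiSt(v)$ consists of the elements of $G$ supported below $v$, and $\RiSt(k)$ is the product of the rigid stabilizers of the vertices of level $k$.
The group is \emph{branch} if it is transitive on each level and each $\RiSt(k)$ has finite index.
If all alphabets are equal and $G$ contains the sections of its elements, then $G$ is \emph{self-similar}.
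It is then \emph{contracting} if some finite set contains all sufficiently deep sections of every element.
We refer to~\cite{BGS,Nekrashevych} for background.

\subsection{Return maps}
Let $K$ be a group and let $A\leq\Sym(X)$ with $X$ finite.
We use the notation $\pi(g)$ and $g_x$ also for elements of $K\wr_XA=K^X\rtimes A$.
If $x\in X$ lies on a cycle of $\pi(g)$ of length $\ell(x)$, then the \emph{return map} of $g$ at $x$ is
\[
g[x]=(g^{\ell(x)})_x\in K .
\]
The following facts are standard.

\begin{lemma}\label{lem:return}
Let $g,h\in K\wr_XA$.
\begin{enumerate}
\item Return maps of $g$ at letters of the same cycle are conjugate.
\item We have $g\sim h$ if and only if there is $a\in A$ with $a\pi(g)a^{-1}=\pi(h)$ and $g[x]\sim h[ax]$ for all $x\in X$.
\item The order of $g$ is the least common multiple of the numbers $\ell(x)\cdot\operatorname{ord}(g[x])$.
\item If $\pi(g^e)=\pi(g)$, then $g^e[x]=g[x]^e$ for all $x\in X$.
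\end{enumerate}
\end{lemma}

\begin{proof}
Conjugation by $K^X$ preserves the conjugacy class of each return map.
It can be used to make all sections along a cycle trivial except one, and to replace the remaining one by any conjugate.
This gives (1)--(3), and (4) is immediate from~\eqref{eq:sections}.
\end{proof}

\section{Constructing a finitely presented branch group}\label{sec:fp}

\noindent Throughout this section we fix $\kappa\in\N$.
The group $\Gamma$ that we construct is finitely presented for every $\kappa$. The value of $\kappa$ will be chosen in Section~\ref{sec:machine}.

\subsection{Admissible groups}
We call a finite group \emph{admissible} if each of its composition factors is isomorphic to $\SL_k(\FF)$ for some $k\geq5$.
The class of admissible groups is closed under quotients, extensions and finite subdirect products.
For $k\geq5$ the group $\SL_k(\FF)$ is simple and has trivial Schur multiplier~\cite{Steinberg}.
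By the Lyndon--Hochschild--Serre spectral sequence, every admissible group $Q$ therefore satisfies $H_1(Q;\Z)=H_2(Q;\Z)=0$.

\begin{lemma}\label{lem:hopf}
If $C$ is a perfect group and $C/K$ is admissible, then $K=[C,K]$.
\end{lemma}

\begin{proof}
The sequence $H_2(C/K;\Z)\to K/[C,K]\to H_1(C;\Z)$ is exact, and its outer terms vanish.
\end{proof}

\subsection{The alphabet}
Let $\D=\{1,2,3\}\times\{1,\ldots,13\}$. We call its elements \emph{symbols} and fix one symbol $O$.
The set of \emph{types} is $\U=\D\sqcup\{\circ\}$, where $\circ$ will stand for ``rooted''.
The set $J=\D\times\{1,2\}$ has $78=\binom{13}{2}$ elements, so we can fix a bijection $j\mapsto c_j$ from $J$ to the set of two-element subsets of $\{1,\ldots,13\}$.
We put
\[
I_{(V,1)}=\{V\},\qquad I_{(V,2)}=\{V,O\}.
\]

We now define a finite set $\Omega$ of letters. At the same time we declare which symbols are \emph{active} at each letter, and with which type.
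\begin{itemize}
\item There is a letter $*$, at which every symbol $V$ is active with type $V$.
\item For $V\in\D$, $U\in\U$ and $1\leq k\leq\kappa$ there is a \emph{private letter} $x(V,U,k)$. Only $V$ is active there, and it has type $U$.
\item For $j=(V,\epsilon)\in J$ there is a \emph{wiring letter} $w_j$. For each $m\in c_j$, the symbol $(1,m)$ is active at $w_j$ with type $V$, and $(3,m)$ is active with type $\circ$. If $|I_j|=2$, then moreover $(2,m)$ is active with type $O$. No other symbol is active at $w_j$.
\item For each $U\in\U$ there is a set $Z_U$ of five letters at which no symbol is active.
\end{itemize}
Let $\Omega(V,U)$ be the set of letters at which $V$ is active with type $U$. Let $\Omega_0$ be the set of letters in $\Omega$ at which $O$ is not active.

Our alphabet $X$ is the set of non-zero vectors in the $\FF$-vector space with basis $\Omega$.
No symbol is active at a letter of $X\setminus\Omega$.
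For $Z\subseteq\Omega$, let $\SL(Z)$ be the special linear group of the span of $Z$, acting trivially on $\Omega\setminus Z$.
The group $T=\SL(\Omega)$ is $2$-transitive on $X$.
By the commutator relations between elementary matrices,
\begin{equation}\label{eq:overlap}
\langle\SL(Z),\SL(Z')\rangle=\SL(Z\cup Z')\quad\text{whenever }Z\cap Z'\neq\emptyset .
\end{equation}
For $j\in J$ we define an admissible subgroup $E_j\leq T$ by
\begin{align*}
E_{(V,1)}&=\prod_{U\in\U}\SL\bigl(\Omega(V,U)\cup Z_U\bigr),\\
E_{(V,2)}&=\prod_{U\in\U}\SL\bigl(\{x(V,U,1),x(O,U,1)\}\cup Z_U\bigr)\qquad(V\neq O),\\
E_{(O,2)}&=\SL(\Omega_0).
\end{align*}
The pairwise disjoint subsets of $\Omega$ that appear in the definition of $E_j$ are its \emph{blocks}.

\subsection{The group \texorpdfstring{$\Gamma$}{Gamma}}
Consider the admissible group
\[
B=T^\kappa\times\prod_{j\in J}E_j .
\]
The coordinates of $b\in B$ are written $b_k$ for $1\leq k\leq\kappa$ and $b_j$ for $j\in J$. We regard all of them as elements of $T$.
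For each symbol $V$ let $F_V=\{V(b)\mid b\in B\}$ be a copy of $B$, and let $F_\circ=T$.
Let $F$ be the free product of the groups $F_U$ with $U\in\U$.

We define a homomorphism $F\to F\wr_XT$ that is the identity on $T$ by setting $\pi(V(b))=1$ and
\[
V(b)_x=\begin{cases}
U(b)&\text{if $V$ is active at $x$ with type $U\in\D$},\\
b_k&\text{if $x=x(V,\circ,k)$},\\
b_j&\text{if $x=w_j$ and $V$ is active at $x$ with type $\circ$},\\
1&\text{if $V$ is not active at $x$}.
\end{cases}
\]
Thus every $f\in F$ has sections $f_x\in F$, and the rule $f(xw)=\pi(f)(x)f_x(w)$ defines an action of $F$ on the tree $X^*$.
Let $R$ be the kernel of this action and let $\Gamma=F/R$. Images in $\Gamma$ are indicated by a bar.
The finite set $\bigcup_U\overline F_U$ generates $\Gamma$ and is closed under taking sections, so $\Gamma$ is an automata group.

We first apply the commutator trick of Grigorchuk and Segal~\cite{Grigorchuk,Segal}.

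\begin{lemma}\label{lem:extract}
Let $x=x(V,U,1)$ and $z\in Z_U$. Then the image of $\langle F_V,\SL(\{x,z\})\rangle$ in $\Gamma$ contains $\sigma_x(\overline F_U)$.
\end{lemma}

\begin{proof}
The group $\SL(\{x,z\})$ permutes $x$, $z$ and $x+z$ transitively. It fixes all letters other than $x$ at which $V$ is active, and $V$ is not active at $z$ or $x+z$.
Hence, for $e\in\SL(\{x,z\})$ with $ex\neq x$, the element $V(b)\,e\,V(b)^{-1}e^{-1}$ acts as $\sigma_x(u)\sigma_{ex}(u)^{-1}$, where $u$ is the image of $V(b)_x$.
Here $u$ ranges over all of $\overline F_U$.
The commutator of $\sigma_x(u)\sigma_z(u)^{-1}$ and $\sigma_x(u')\sigma_{x+z}(u')^{-1}$ is $\sigma_x([u,u'])$.
Since $F_U$ is perfect, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:branch}
We have $\Gamma=\Gamma\wr_XT$. The group $\Gamma$ is regular branch and just infinite, and each of its subgroups of finite index contains a copy of $\Gamma$.
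\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extract} and the transitivity of $T$, the group $\Gamma$ contains $\sigma_x(\Gamma)$ for all $x\in X$.
So $\Gamma=\Gamma\wr_XT$, and $\RiSt(k)=\St(k)=\Gamma^{X^k}$ for all $k$.
Every non-trivial normal subgroup of a branch group contains the commutator subgroup of some $\RiSt(k)$; see the proof of~\cite[Theorem~4]{Grigorchuk}.
As $\Gamma$ is perfect, every non-trivial normal subgroup of $\Gamma$ contains some $\St(k)$. This gives the remaining claims.
\end{proof}

Our presentation of $\Gamma$ will come from the following finitely generated perfect subgroups of $F$:
\[
C_*=\langle F_V\mid V\in\D\rangle,\qquad C_j=\langle E_j,\,F_V\mid V\in I_j\rangle\quad(j\in J).
\]
The group $C_*$ fixes $X$, so taking the section at a letter is a homomorphism on $C_*$.
At $*$ this homomorphism is the identity, and at $w_j$ its image is $C_j$.

\begin{lemma}\label{lem:finite}
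The groups $\overline C_*$ and $\overline C_j$ are finite and admissible.
\end{lemma}

\begin{proof}
For $I\subseteq\D$ and $E\leq T$, let $K(I,E)$ be the image in $\Gamma$ of $\langle E,F_V\mid V\in I\rangle$.

Suppose that $I\subseteq I_j$, and let $K$ be the normal closure of $K(I,1)$ in $K(I,E_j)$.
Then $K(I,E_j)/K\cong E_j$, and $K$ is a subdirect product of its groups of sections $K_x$, $x\in X$.
The group $K_x$ is generated by the sections of $K(I,1)$ at the letters in the $E_j$-orbit of $x$. There are three cases.
\begin{itemize}
\item The letter $x$ lies in the span of a block of $E_j$. By the choice of the blocks, $K_x$ is then trivial or equal to some $\overline F_U$, and hence admissible.
\item The letter $x$ lies in $\Omega$ but in no block. Then $E_j$ fixes $x$, and $K_x$ is the group of sections of $K(I,1)$ at $x$.
\item Otherwise the orbit of $x$ misses $\Omega$, and $K_x$ is trivial.
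\end{itemize}
Thus $K(I,E_j)$ is admissible provided that the groups of sections of $K(I,1)$ at all letters are admissible.

\smallskip\noindent\emph{Step 1.}
If $|I|\leq1$, these groups of sections are quotients of $B$. So $K(I,E_j)$ is admissible whenever $I\subseteq I_j$ and $|I|\leq1$.

\smallskip\noindent\emph{Step 2.}
Let $V\neq V'$ be symbols and let $C=F_V*F_{V'}$.
Call a homomorphism $C\to F$ a \emph{relabelling} if it has the form $V(b)\mapsto U(b)$, $V'(b)\mapsto U'(b)$ for two distinct symbols $U$ and $U'$.
Let $\eta$ be a relabelling and let $x\in X$.
Then the homomorphism $f\mapsto\eta(f)_x$ is either a relabelling again, or its image in $\Gamma$ is a quotient of $B$ or a group from Step~1.

Start with the inclusion $C\to F$, and keep taking sections as long as relabellings appear.
There are only finitely many relabellings, so this produces finitely many homomorphisms $C\to\Gamma$ of the second kind.
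Since the image of a relabelling fixes $X$, an element of $C$ acts trivially on the tree if and only if all these homomorphisms kill it.
So $K(\{V,V'\},1)$ is a finite subdirect product of admissible groups, and is admissible.

\smallskip\noindent\emph{Step 3.}
By Steps~1 and~2, all groups of sections of $K(I_j,1)$ at letters are admissible. Hence so is $\overline C_j=K(I_j,E_j)$.

\smallskip\noindent\emph{Step 4.}
Every element of $C_*$ is its own section at $*$, so it acts trivially if and only if its sections at all letters $x\neq*$ do.
Hence $\overline C_*$ is a subdirect product of the groups $\overline C_j$ and of finitely many quotients of $B$.
\end{proof}

Consider a word whose entries lie in the free factors of $F$. We call an entry \emph{directed} if it lies in some $F_V$ with $V\in\D$, and \emph{rooted} if it lies in $T$.
When we compute a section at a letter by~\eqref{eq:sections}, the rooted entries contribute nothing, and each directed entry contributes at most one entry. This proves the following.

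\begin{lemma}\label{lem:shorter}
Let $f\in F$ be represented by a word with $m$ directed entries, and let $x\in X$.
Then either $f_x\in C_*$, or $f_x$ is represented by a word with fewer than $m$ directed entries. \qed
\end{lemma}

\begin{corollary}\label{cor:contracting}
The group $\Gamma$ is contracting.
\end{corollary}

\begin{proof}
The group $\overline C_*$ is finite and each of its elements has finitely many sections. So the set $\mathcal N$ of all these sections is finite.
By Lemma~\ref{lem:shorter}, a word with $m$ directed entries has all its sections of depth greater than $m$ in $\mathcal N$.
\end{proof}

\subsection{A finite presentation}
Let $N$ be the normal closure in $F$ of the subgroups $C_*\cap R$ and $C_j\cap R$, $j\in J$, and let $P=F/N$.
By Lemma~\ref{lem:finite} these subgroups are finitely generated. As $F$ is a free product of finitely many finite groups, $P$ is finitely presented.
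Our aim is to show that $N=R$.

We regard $T$ as a subgroup of $P$.
The map $C_j\to P$ induces a homomorphism $\iota_j\colon\overline C_j\to P$, and $\iota_j$ agrees with $\iota_{j'}$ on the image of $C_j\cap C_{j'}$.
We first show that the wreath decomposition can be carried out inside $P$.

\begin{lemma}\label{lem:wreath}
There are homomorphisms $\omega_x\colon F\to P$, $x\in X$, such that
\begin{enumerate}
\item $t\,\omega_x(f)\,t^{-1}=\omega_{tx}(f)$ for all $t\in T$ and $f\in F$;
\item $\omega_x(F)$ and $\omega_y(F)$ commute whenever $x\neq y$;
\item the image of every $f\in F$ in $P$ is $\pi(f)\prod_{x\in X}\omega_x(f_x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extract}, the group $\overline C_{(V,1)}$ contains $\sigma_y(\overline F_U)$ for $y=x(V,U,1)$. By conjugation, it does so for all $y\in\Omega(V,U)\cup Z_U$.

\smallskip\noindent\emph{Definition and (1).}
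Fix $U\in\U$, write $x_U=x(O,U,1)$, and define a homomorphism
\[
s_U\colon F_U\to P,\qquad u\mapsto\iota_{(O,1)}\bigl(\sigma_{x_U}(\overline u)\bigr).
\]
Let $L$ be the group of elements of $T$ that centralize $s_U(F_U)$. We claim that $L$ contains the stabilizer of $x_U$ in $T$.

Computing in $\overline C_{(O,1)}$, we see that $L$ contains the stabilizer of $x_U$ in $E_{(O,1)}$.
In particular, $L$ contains $\SL(Z\setminus\{x_U\})$ for every block $Z$ of $E_{(O,1)}$.
It also contains the transvection that adds $x_U$ to a chosen basis vector $z\in Z_U$ and fixes the other basis vectors.

By Lemma~\ref{lem:extract}, the group $s_U(F_U)$ lies in the subgroup of $P$ generated by $F_O$ and $\SL(\{x_U,z\})$.
The group $\SL(\Omega_0\setminus\{z\})$ commutes with the image of $F_O$ in $P$, because it does so in $\overline C_{(O,2)}$. It also commutes with $\SL(\{x_U,z\})$ in $T$.
Hence it lies in $L$.

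Each of the sets $Z\setminus\{x_U\}$ meets $\Omega_0\setminus\{z\}$, and together with $\Omega_0\setminus\{z\}$ they cover $\Omega\setminus\{x_U\}$.
So $L$ contains $\SL(\Omega\setminus\{x_U\})$ by~\eqref{eq:overlap}.
This group and the above transvection generate the stabilizer of $x_U$, which proves the claim.

For $u\in F_U$ and $y\in X$ we can now define $\omega_y(u)=t\,s_U(u)\,t^{-1}$, where $t\in T$ is any element with $tx_U=y$.
As $F$ is a free product, this defines homomorphisms $\omega_y\colon F\to P$, and they satisfy (1).

\smallskip\noindent\emph{Comparison.}
We claim that
\begin{equation}\label{eq:compare}
\iota_{(V,1)}\bigl(\sigma_y(\overline u)\bigr)=\omega_y(u)\qquad\text{for all }u\in F_U,\ y\in\Omega(V,U)\cup Z_U .
\end{equation}
Conjugating by $E_{(V,1)}$ and using (1), we may assume that $y=x(V,U,1)$.
For $V=O$ the claim is then the definition of $s_U$.
For $V\neq O$ put $j=(V,2)$.
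By Lemma~\ref{lem:extract}, the element $\sigma_y(\overline u)$ lies in the image of $C_{(V,1)}\cap C_j$, and $\sigma_{x_U}(\overline u)$ lies in the image of $C_{(O,1)}\cap C_j$.
Choosing $e\in E_j$ with $ex_U=y$, we obtain
\[
\iota_{(V,1)}\bigl(\sigma_y(\overline u)\bigr)=\iota_j\bigl(e\,\sigma_{x_U}(\overline u)\,e^{-1}\bigr)=e\,s_U(u)\,e^{-1}=\omega_y(u).
\]

\smallskip\noindent\emph{Proof of (2).}
Let $U,U'\in\U$ and $z\in Z_{U'}$.
The subgroups $\sigma_{x_U}(\overline F_U)$ and $\sigma_z(\overline F_{U'})$ of $\overline C_{(O,1)}$ commute.
By~\eqref{eq:compare}, so do $\omega_{x_U}(F_U)$ and $\omega_z(F_{U'})$.
Now (2) follows from (1) and the $2$-transitivity of $T$.

\smallskip\noindent\emph{Proof of (3).}
By (1) and (2), the expression in (3) is a homomorphism in $f$. So it suffices to consider $f\in T$, where there is nothing to prove, and $f=V(b)$.
In $\overline C_{(V,1)}$ we have $\overline f=\prod_y\sigma_y(\overline{f_y})$, where $y$ runs through the letters at which $V$ is active.
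Applying $\iota_{(V,1)}$ and~\eqref{eq:compare} gives the result.
\end{proof}

The purpose of the letter $*$ and of the wiring letters is that the defining relations of $P$ reappear one level further down.

\begin{lemma}\label{lem:lift}
Let $C$ be one of the groups $C_*$ and $C_j$, and let $r\in C\cap R$. Then there are $\widetilde r\in N$ and $x\in X$ with $\widetilde r_x=r$ in $F$.
\end{lemma}

\begin{proof}
For $C=C_*$ take $\widetilde r=r$ and $x=*$.

Let $C=C_j$ and $c_j=\{m,m'\}$. For $i\in\{1,2,3\}$ write $V_i=(i,m)$ and $V_i'=(i,m')$.
Since $B$ is perfect, every $b\in B$ can be written as $\prod_l[\beta_l,\beta_l']$ with $\beta_l,\beta'_l\in B$. We put
\[
\lambda_i(b)=\prod_l\,[V_i(\beta_l),V_i'(\beta_l')]\in C_* .
\]
At every letter other than $*$ and $w_j$, at least one of $V_i$ and $V_i'$ is inactive. So the section of $\lambda_i(b)$ at such a letter is trivial in $F$.
The section of $\lambda_i(b)$ at $w_j$ is $V_i(b)_{w_j}$.
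As $i$ and $b$ vary, the latter elements exhaust $E_j$ and the groups $F_V$ with $V\in I_j$.

Hence a suitable product $\widetilde r$ of elements $\lambda_i(b)$ has section $r$ at $w_j$, section $\widetilde r$ at $*$, and trivial section elsewhere.
As $r\in R$, the element $\widetilde r$ acts trivially on the tree. Thus $\widetilde r\in C_*\cap R\subseteq N$.
\end{proof}

\begin{proposition}\label{prop:fp}
We have $N=R$. In particular, $\Gamma$ is finitely presented.
\end{proposition}

\begin{proof}
We first show that $\omega_x(N)=1$ for all $x\in X$.
Let $C$, $r$, $\widetilde r$ and $x$ be as in Lemma~\ref{lem:lift}.
Since $\widetilde r$ is trivial in $P$, Lemma~\ref{lem:wreath}(3) gives
\[
\omega_x(r)^{-1}=\prod_{y\neq x}\omega_y(\widetilde r_y).
\]
By Lemma~\ref{lem:wreath}(2), the element $\omega_x(r)$ therefore commutes with $\omega_x(F)$. By Lemma~\ref{lem:wreath}(1), this conclusion holds for every letter $x$.
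Thus $\omega_x$ kills $[C,C\cap R]$, which equals $C\cap R$ by Lemmas~\ref{lem:hopf} and~\ref{lem:finite}.
Hence $\omega_x(N)=1$.

Clearly $N\subseteq R$. Conversely, let $f\in R$ be represented by a word with $m$ directed entries. We show that $f\in N$ by induction on $m$.
We have $\pi(f)=1$, and $f_x\in R$ for all $x\in X$.
By Lemma~\ref{lem:shorter}, each $f_x$ lies in $C_*\cap R\subseteq N$ or lies in $N$ by induction.
So the image of $f$ in $P$ is $\prod_x\omega_x(f_x)=1$.
\end{proof}

\section{Unsolvability of the conjugacy problem}\label{sec:machine}

\subsection{An arithmetic machine}
We use Conway's encoding~\cite{Conway} of counter machines.

\begin{lemma}\label{lem:conway}
There are $q\geq2$, a partition $\Z/q\Z=\R\sqcup\R_0\sqcup\R_1$, and integers $u_r\geq1$ and $d_r\geq2$ for $r\in\R$, where $d_r$ divides both $q$ and $r$, with the following property.
For $a\in\N$ with residue $r\in\R$ put $\theta(a)=u_ra/d_r$.
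Let $\A_i$ be the set of $a\in\N$ such that some iterate $\theta^k(a)$, $k\geq0$, is defined and has residue in $\R_i$.
Then no recursive set contains $\A_0$ and is disjoint from $\A_1$.
\end{lemma}

\begin{proof}
There is a partial recursive function with values in $\{0,1\}$ whose two fibres cannot be separated by a recursive set.
It is computed by a counter machine with two halting states, one for each value~\cite{Minsky}.
An instruction of such a machine either increments a counter, or tests a counter and decrements it if it is non-zero. In each case it also prescribes the next state.

Assign distinct primes $\alpha_i$ to the states and $\beta_l$ to the counters, and let $q$ be the product of all these primes.
Encode the configuration with state $i$ and counter values $m_l$ by $a=\alpha_i\prod_l\beta_l^{m_l}$.
If $i$ is not a halting state, then the next configuration is encoded by $ua/d$, where $(u,d)$ is one of
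\[
(\alpha_{i'}\beta_l,\ \alpha_i),\qquad(\alpha_{i'},\ \alpha_i\beta_l),\qquad(\alpha_{i'},\ \alpha_i).
\]
The pair $(u,d)$ depends only on the residue of $a$ modulo $q$, and $d$ divides both $a$ and $q$.
Let $\R$ consist of the residues of non-halting configurations, let $\R_1$ consist of the residues of halting configurations with value $1$, and let $\R_0$ be the rest.
\end{proof}

We set $u_r=0$ for $r\notin\R$. We put $\ell_0=2\max_ru_r+4$ and fix a prime $p>\ell_0$.

\subsection{The elements \texorpdfstring{$g_a$}{g\_a}}
From now on we omit the bars and compute in $\Gamma$.
Fix two distinct symbols $V$ and $W$. Call a letter \emph{blank} if it is a private letter of some third symbol.
We choose $\kappa$ so large that the following pairwise distinct letters can be found in $\Omega$:
\begin{itemize}
\item a letter $x_1$ of the form $x(V,V,k)$;
\item letters $x_0$ and $z_r$, $r\in\Z/q\Z$, of the form $x(V,\circ,k)$;
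\item for $r\in\R$ and $1\leq i\leq u_r$, a set $Y_{r,i}$ of $d_r$ letters, consisting of a letter $y_{r,i}$ of the form $x(W,W,k)$, a letter $y'_{r,i}$ of the form $x(W,\circ,k)$, and blank letters;
\item blank letters $v_{r,i}$ for $r\in\Z/q\Z$ and $0\leq i\leq u_r$;
\item a set $\Delta$ of $p$ further blank letters.
\end{itemize}
We also write $y_{r,u_r+1}=z_r$.

Permutations of $\Omega$ are elements of $T$. We define four of them; each fixes all letters of $\Omega$ that are not mentioned in its definition.
\begin{itemize}
\item $\tau$ maps $v_{r,0}$ to $v_{r+1,0}$ for all $r$, and acts on each $Y_{r,i}$ as a $d_r$-cycle with $\tau(y_{r,i})=y'_{r,i}$.
\item $\nu$ is a $p$-cycle on $\Delta$.
\item $s$ swaps $x_1$ with $v_{0,0}$, and swaps $y_{r,i}$ with $v_{r,i}$ for $1\leq i\leq u_r$.
\item $t$ swaps $x_0$ with $x_1$, swaps $v_{r,i-1}$ with $y_{r,i}$ for $1\leq i\leq u_r+1$, and acts on $\Delta$ as an involution that inverts $\nu$.
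\end{itemize}
Note that $s$, $t$ and $t\nu$ are involutions.

Let $\zeta=W(b)\tau$, where $b_k=\tau$ for $1\leq k\leq\kappa$ and $b_j=1$ for $j\in J$.
By~\eqref{eq:sections}, the return map of $\zeta$ at $y_{r,i}$ is $W(b)\tau=\zeta$. Therefore
\begin{equation}\label{eq:odometer}
\zeta^a(y_{r,i})=y_{r,i}\quad\text{and}\quad(\zeta^a)_{y_{r,i}}=\zeta^{a/d_r}\qquad\text{whenever }d_r\mid a .
\end{equation}
Next, let $\rho=V(c)$, where $c\in B$ is chosen such that
\[
\rho_{x_0}=t,\qquad
\rho_{z_r}=\begin{cases}s&\text{if }r\in\R,\\ t&\text{if }r\in\R_0,\\ t\nu&\text{if }r\in\R_1,\end{cases}
\]
and all remaining coordinates of $c$ are trivial.
Then $\rho^2=1$ and $\rho_{x_1}=\rho$. Moreover $\rho$ commutes with $\nu$, because $\nu$ fixes every letter at which $V$ is active.
For $a\in\N$ we define
\[
g_a=\rho\,t\,\zeta^as\,\zeta^{-a}.
\]

\begin{lemma}\label{lem:step}
Let $a\in\N$ have residue $r$. Then the order of $\pi(g_a)$ divides $\ell_0!$, and
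\[
g_a[x_1]=\begin{cases}g_{\theta(a)}&\text{if }r\in\R,\\ \rho&\text{if }r\in\R_0,\\ \rho\nu&\text{if }r\in\R_1.\end{cases}
\]
The return maps of $g_a$ on all cycles that do not contain $x_1$ have order at most $2$.
\end{lemma}

\begin{proof}
Put $s_a=\zeta^as\zeta^{-a}$.
On $\Omega$ this involution swaps $x_1$ with $v_{r,0}$, with trivial sections.
For all $r'$ and $1\leq i\leq u_{r'}$ it also swaps $v_{r',i}$ with $\tau^a(y_{r',i})$. Its section at the first of these two letters is $(\zeta^a)_{y_{r',i}}$, and its section at the second is the inverse of this element.
All other letters of $\Omega$ are fixed by $s_a$, with trivial section.
The set $X\setminus\Omega$ is invariant under $g_a$, and all sections of $g_a$ on it are trivial.

Form the graph on $\Omega$ whose edges are the pairs swapped by $t$ or by $s_a$.
Give $x_0$ height $0$ and $x_1$ height $1$. Give $v_{r',i}$ height $2i+2$, the letters of $Y_{r',i}$ height $2i+1$, and $z_{r'}$ height $2u_{r'}+3$.
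Apart from some isolated edges in $\Delta$, every edge joins consecutive heights, and every vertex has at most one edge going up and at most one going down.
So each component is a path with at most $\ell_0$ vertices.
Its edges come alternately from $t$ and from $s_a$. Hence the component is a single cycle of $\pi(g_a)$, and in following this cycle one crosses each edge once in each direction.
As $\pi(g_a)$ is determined by its action on $\Omega$, its order divides $\ell_0!$.

Since $d_r\mid a$ when $r\in\R$, the component of $x_1$ is the path
\[
x_0,\ x_1,\ v_{r,0},\ y_{r,1},\ v_{r,1},\ \ldots,\ y_{r,u_r},\ v_{r,u_r},\ z_r .
\]
Starting at $x_1$, the cycle runs up to $z_r$, then down to $x_0$, and then back to $x_1$.
By~\eqref{eq:odometer} it collects the section $\zeta^{-a/d_r}$ exactly $u_r$ times on the way up, and $\zeta^{a/d_r}$ exactly $u_r$ times on the way down.
With $a'=\theta(a)$ for $r\in\R$ and $a'=0$ otherwise, we get
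\[
g_a[x_1]=\rho_{x_1}\rho_{x_0}\,\zeta^{a'}\rho_{z_r}\,\zeta^{-a'}=\rho\,t\,\zeta^{a'}\rho_{z_r}\,\zeta^{-a'}.
\]
This is the stated formula.

Any other component contains at most one letter at which $V$ is active, and such a letter is an end of the path.
If we start at that end, the sections of $s_a$ cancel in nested pairs.
So the return map there is trivial or a section of $\rho$, and has order at most $2$.
\end{proof}

Since $p$ does not divide $\ell_0!$, we can fix $e\in\N$ with $e\equiv1\pmod{\ell_0!}$ and $p\mid e$. Note that $e$ is odd.

\begin{proposition}\label{prop:separate}
If $a\in\A_0$, then $g_a$ and $g_a^e$ are conjugate in $\Gamma$. If $a\in\A_1$, then $g_a$ and $g_a^e$ have different finite orders.
\end{proposition}

\begin{proof}
In both cases we use induction on the number of steps that $a$ needs to reach $\R_0\cup\R_1$.

Let $a\in\A_0$.
By Lemma~\ref{lem:step} we have $\pi(g_a^e)=\pi(g_a)$. So the return maps of $g_a^e$ are the $e$-th powers of those of $g_a$.
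Return maps of order at most $2$ are equal to their $e$-th powers.
The return map at $x_1$ is either $\rho=\rho^e$, or it is $g_{\theta(a)}$, which is conjugate to its $e$-th power by induction.
Since $\Gamma=\Gamma\wr_XT$, Lemma~\ref{lem:return} shows that $g_a\sim g_a^e$.

Let $a\in\A_1$.
The return map at $x_1$ is $\rho\nu$ or $g_{\theta(a)}$, so it has finite order divisible by $p$. All return maps on the other cycles have finite order.
By Lemma~\ref{lem:return}(3), the order of $g_a$ is finite and divisible by $p$.
As $p\mid e$, the order of $g_a^e$ is smaller.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:branch}, Corollary~\ref{cor:contracting} and Proposition~\ref{prop:fp}, the automata group $\Gamma$ is regular branch, just infinite, contracting and finitely presented.
The word problem of a finitely generated contracting group is solvable in polynomial time~\cite[Section~2.13]{Nekrashevych}.

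Let $K$ be a finitely generated group containing $\Gamma$.
Words for $g_a$ and $g_a^e$ in the generators of $K$ can be computed from $a$.
By Proposition~\ref{prop:separate}, the set of all $a$ for which $g_a$ and $g_a^e$ are conjugate in $K$ contains $\A_0$ and is disjoint from $\A_1$.
By Lemma~\ref{lem:conway} this set is not recursive, so $K$ has unsolvable conjugacy problem.
Finally, every group commensurable with $\Gamma$ is finitely generated and contains a copy of $\Gamma$, by Lemma~\ref{lem:branch}.
\end{proof}

\section{Preservation of the degree of the conjugacy problem}\label{sec:degree}

\noindent In this section $G$ is a finitely generated $\EFRF$ group with solvable word problem.
Passing from $G$ to $G\times\Z$ preserves these properties and the degree of the conjugacy problem, and $G\to G\times\Z$ is a Frattini embedding. So we assume that $G$ is infinite.

We modify the construction in~\cite[Section~4]{BS}.
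The alternating groups will act regularly, which leaves enough room to keep the spine far away from the other letters that carry non-trivial sections.
Kionke and Schesler~\cite{KS} used a separation of this kind to preserve torsion.

\subsection{The alphabets}
Let $A=\Alt(\{0,\ldots,5\})$ and $H=G\times A$. Let $\Sigma$ be the union of $A$ and a finite symmetric generating set of $G$.
By our assumptions, for each $n\in\N$ we can compute a finite quotient $Q_n$ of $G$ in which all non-trivial elements of length at most $n$ survive. We can also make $Q_n$ as large as we wish.
We put $Y_n=Q_n\sqcup\{1,\ldots,5\}$ and require that
\begin{equation}\label{eq:room}
3\,(2|\Sigma|+1)^{3n}\,2^{|Y_n|}<\tfrac12|Y_n|!\,.
\end{equation}
Let $A_n=\Alt(Y_n)$.

As in~\cite{BS}, we define homomorphisms $\varphi_n,\chi_n\colon H\to A_n$.
The permutation $\varphi_n(g,a)$ is left multiplication by $g$ on $Q_n$, composed with $(4\ 5)$ if that is needed to make it even.
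The permutation $\chi_n(g,a)$ is $a$, where $0$ is identified with the identity of $Q_n$.
The $\varphi_n(G)$-conjugates of $\chi_n(A)$ contain all $3$-cycles of the form $(1\ 2\ y)$, so they generate $A_n$.

Call the elements of $\varphi_n(\Sigma)\cup\chi_n(\Sigma)$ \emph{standard}.
Let $\Theta_n\subseteq A_n$ be the set of all $vw^ku$, where $k\in\Z$ and each of $u,v,w$ is a product of at most $n$ standard elements.
Let $c_n=(1\ 2\ 3)\in A_n$.
Elements of $A_n$ have order at most $2^{|Y_n|}$. So by~\eqref{eq:room} we can compute an element
\[
y_n\in A_n\setminus\langle c_n\rangle\Theta_n .
\]
Our $n$-th alphabet is the set $X_n=A_n$, on which $A_n$ acts by left multiplication.
We write $x_n$ for the identity of $A_n$, viewed as a letter.

\subsection{The groups \texorpdfstring{$\Lambda_n$}{Lambda\_n}}
For $h\in H$ we define an automorphism $h^{(n)}$ of the tree with alphabets $X_n,X_{n+1},\ldots$ by $\pi(h^{(n)})=1$ and
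\[
(h^{(n)})_x=\begin{cases}
h^{(n+1)}&\text{if }x=x_n,\\
\varphi_{n+1}(h)&\text{if }x=y_n,\\
\chi_{n+1}(h)&\text{if }x\in\{c_ny_n,\,c_n^2y_n\},\\
1&\text{otherwise}.
\end{cases}
\]
The map $h\mapsto h^{(n)}$ is a homomorphism. It is injective, because for $h\neq1$ and large $k$ one of $\varphi_k(h)$ and $\chi_k(h)$ is non-trivial.
Let $\Lambda_n$ be the group generated by its image $H^{(n)}$ and the rooted group $A_n$.

\begin{lemma}\label{lem:Lambda}
We have $\Lambda_n=\Lambda_{n+1}\wr_{X_n}A_n$. Hence $\Lambda_n$ is a finitely generated branch group.
\end{lemma}

\begin{proof}
The inclusion from left to right is clear. For the converse write $x=x_n$, $y=y_n$ and $c=c_n$.
For $a\in A$, the non-trivial sections of $a^{(n)}$ lie at $x$, $cy$ and $c^2y$. Those of $ca^{(n)}c^{-1}$ lie at $cx$, $c^2y$ and $y$.
Since $y\notin\langle c\rangle$, these two sets of letters meet only in $c^2y$.
As $A$ is perfect, taking commutators shows that $\Lambda_n$ contains $\sigma_{c^2y}(\chi_{n+1}(A))$, and hence also $\sigma_y(\chi_{n+1}(A))$.

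Conjugating by $G^{(n)}$, we find $\sigma_y(A_{n+1})\leq\Lambda_n$. By transitivity the same holds at every letter.
We can therefore cancel the three rooted sections of $h^{(n)}$ and obtain $\sigma_x(h^{(n+1)})\in\Lambda_n$.
So $\Lambda_n$ contains $\sigma_x(\Lambda_{n+1})$ and its conjugates under $A_n$.
\end{proof}

\begin{lemma}\label{lem:frattini}
The map $H\to\Lambda_n$, $h\mapsto h^{(n)}$, is a Frattini embedding.
\end{lemma}

\begin{proof}
Let $\xi_0$ be the ray $x_nx_{n+1}\cdots$. Along every other ray, the sections of $h^{(n)}$ are eventually trivial.
By~\eqref{eq:sections}, it follows that for every $\gamma\in\Lambda_n$ and every ray $\xi$, the section of $\gamma$ at each sufficiently long prefix $v$ of $\xi$ lies in $H^{(n+|v|)}$.

Suppose that $\gamma g^{(n)}\gamma^{-1}=h^{(n)}$ with $g,h\in H$. We may assume that $h\neq1$.
The ray $\xi=\gamma^{-1}(\xi_0)$ is fixed by $g^{(n)}$, and every prefix $v$ of $\xi$ satisfies
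\[
\gamma_v\,(g^{(n)})_v\,\gamma_v^{-1}=h^{(n+|v|)}\neq1 .
\]
This forces $\xi=\xi_0$, and so $(g^{(n)})_v=g^{(n+|v|)}$.
For long $v$ we have $\gamma_v\in H^{(n+|v|)}$. Hence $g$ and $h$ are conjugate in $H$.
\end{proof}

\subsection{Deciding conjugacy}
A \emph{word of level $n$} is a word whose entries are \emph{directed}, that is, of the form $h^{(n)}$ with $h\in\Sigma$, or \emph{rooted}, that is, in $A_n$.
It is \emph{pure} if its entries are all directed or all rooted.
Computing a return map entry by entry with~\eqref{eq:sections} turns a word of level $n$ into a word of level $n+1$, which we call a \emph{return word}.

\begin{lemma}\label{lem:pure}
Let $w$ be a word of level $n$ with at most $m$ directed entries.
\begin{enumerate}
\item Every return word of $w$ has at most $m$ directed entries and at most $3m$ rooted entries, and the rooted entries are standard.
\item If $w$ has at most $n$ rooted entries and they are all standard, then every return word of $w$ is pure.
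\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ lie on a cycle of $\pi(w)$ of length $\ell$.
Consider a directed entry of $w$, and let $u$ be the part of $w$ to its right.
This entry contributes to $(w^\ell)_x$ its sections at the $\ell$ distinct letters $uw^i(x)$, $0\leq i<\ell$.
It therefore contributes at most one directed entry and at most three standard rooted entries. This proves (1).

Suppose that the return word has entries of both kinds.
Then $uw^i(x)=x_n$ and $vw^{i'}(x)\in\langle c_n\rangle y_n$ for some suffixes $u,v$ of $w$ and some integers $i,i'$.
Hence $\pi(v)\pi(w)^{i'-i}\pi(u)^{-1}\in\langle c_n\rangle y_n$.
Under the assumption of (2) this element lies in $\Theta_n$, which contradicts the choice of $y_n$.
\end{proof}

\begin{proposition}\label{prop:degree}
The group $\Lambda_1$ has solvable word problem, and its conjugacy problem is Turing equivalent to that of $G$.
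\end{proposition}

\begin{proof}
By Lemma~\ref{lem:frattini}, the map $G\to H\to\Lambda_1$ is a Frattini embedding. So the conjugacy problem of $G$ reduces to that of $\Lambda_1$.

Conversely, suppose that we are given two words of level $1$, each with at most $m$ directed entries.
By Lemmas~\ref{lem:return}(2) and~\ref{lem:Lambda}, the conjugacy of two words of level $n$ in $\Lambda_n$ is a computable Boolean combination of conjugacy questions in $\Lambda_{n+1}$ between their return words.
We apply this reduction for $n=1,\ldots,3m+2$.
By Lemma~\ref{lem:pure}, we are left with finitely many conjugacy questions between pure words of level $k=3m+3$. They are of three kinds.
\begin{itemize}
\item Two elements of $A_k$ are conjugate in $\Lambda_k$ if and only if they are conjugate in $A_k$, since $\pi$ is a retraction onto $A_k$.
\item An element of $A_k$ is conjugate to an element of $H^{(k)}$ if and only if both are trivial, since $H^{(k)}$ lies in the kernel of $\pi$.
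\item Two elements of $H^{(k)}$ are conjugate in $\Lambda_k$ if and only if the corresponding elements of $H=G\times A$ are conjugate, by Lemma~\ref{lem:frattini}.
\end{itemize}
All of these can be decided with an oracle for the conjugacy problem of $G$.
If one of the two input words is empty, then each of the final questions asks whether a pure word is trivial. In that case the solution of the word problem of $G$ suffices.
\end{proof}

\section{Effective residual finiteness and the range of degrees}

\noindent It remains to show that the hypothesis of Section~\ref{sec:degree} is necessary, and that the groups satisfying it realize every recursively enumerable degree.

\begin{proposition}\label{prop:efrf}
Every finitely generated branch group $\Lambda$ with solvable word problem is $\EFRF$.
\end{proposition}

\begin{proof}
Let $S$ be a finite symmetric generating set of $\Lambda$.
Call a tuple $(K_1,\ldots,K_l)$ of finitely generated subgroups a \emph{system} if the following hold:
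\begin{itemize}
\item the $K_i$ are non-abelian and commute with one another;
\item for all $s\in S$ and all $i$ there is $j$ with $sK_is^{-1}\leq K_j$.
\end{itemize}
Given generators of the $K_i$, these conditions can be confirmed by a finite search using the word problem. So we can enumerate all systems.

Let $(K_1,\ldots,K_l)$ be a system.
For every $g\in\Lambda$ and every $i$ there is $j$ with $gK_ig^{-1}\leq K_j$. This $j$ is unique, since distinct members of a system have abelian intersection.
We obtain an action of $\Lambda$ on $\{1,\ldots,l\}$, and the search above computes it on $S$.

Now consider the rigid stabilizers of the vertices of level $k$.
They are direct factors of the finite index subgroup $\RiSt(k)$, so they are finitely generated.
They are non-trivial, since $\Lambda$ is infinite and transitive on each level.
They are non-abelian, since an element of $\RiSt(v)$ that moves a vertex $u$ commutes with no non-trivial element of $\RiSt(u)\leq\RiSt(v)$.
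So they form a system, and the associated action is the action on level $k$.

Thus every non-trivial element of $\Lambda$ acts non-trivially on some system, and we find one by running through the enumeration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} and Corollary~\ref{cor:solvable}]
Being $\EFRF$ and having solvable word problem both pass to finitely generated subgroups. So (1) implies (2) by Proposition~\ref{prop:efrf}.
By Lemmas~\ref{lem:Lambda} and~\ref{lem:frattini} and Proposition~\ref{prop:degree}, (2) implies (3), with $\Lambda=\Lambda_1$.
Clearly (3) implies (1).

The corollary follows, because a solvable conjugacy problem implies a solvable word problem and passes to finitely generated Frattini embedded subgroups.
\end{proof}

The last lemma uses Mihailova's fibre product~\cite{Mihailova} in the manner of Bogopolski, Martino and Ventura~\cite{BMV}.

\begin{lemma}\label{lem:input}
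For every finitely presented group $K$ there is a finitely generated $\EFRF$ group $G$ with solvable word problem whose conjugacy problem is Turing equivalent to the word problem of $K$.
\end{lemma}

\begin{proof}
Let $K=\langle S\mid\mathcal W\rangle$. Let $\Phi_0$ and $\Phi$ be the free groups on $S$ and on $S\sqcup\mathcal W$, respectively.
Define epimorphisms $\alpha_1,\alpha_2\colon\Phi\to\Phi_0$ that are the identity on $S$ and send $r\in\mathcal W$ to $1$ and to the word $r$, respectively.
The image of $(\alpha_1,\alpha_2)$ is
\[
M=\{(a_1,a_2)\in\Phi_0\times\Phi_0\mid a_1=a_2\text{ in }K\}.
\]
Let $\Phi$ act on $L=\FF[\Phi_0]\oplus\FF[\Phi_0]$ by left multiplication through $\alpha_1$ and $\alpha_2$, and let $G=L\rtimes\Phi$.

This group is finitely generated and has solvable word problem.
An element outside $L$ survives in a finite quotient of $\Phi$.
A non-trivial element of $L$ survives in $\FF[Q]^2\rtimes Q^2$, where $Q$ is a finite quotient of $\Phi_0$ into which the supports of its two coordinates inject.
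Such quotients can be found by searching, so $G$ is $\EFRF$.

We now decide whether $(w,f)$ and $(w',f')$ are conjugate in $G$. Using the solution of the conjugacy problem in $\Phi$, we may assume that $f=f'$.

Suppose first that $f\neq1$. Compute a generator $h$ of the centralizer of $f$, say with $f=h^l$ and $l\geq1$.
The two elements are conjugate if and only if $w'-h^kw\in(1-f)L$ for some $k$. As $f$ acts trivially on $L/(1-f)L$, it suffices to test $0\leq k<l$.
For $1\neq a\in\Phi_0$, an element of $\FF[\Phi_0]$ lies in $(1-a)\FF[\Phi_0]$ if and only if its support meets every coset $\langle a\rangle x$ in an even number of points.
So this case is decidable without an oracle.

Suppose now that $f=1$. We have to decide whether there is $(a_1,a_2)\in M$ with $a_1w_1=w_1'$ and $a_2w_2=w_2'$.
If $w_i\neq0$, then the $i$-th equation has at most one solution in the torsion-free group $\Phi_0$, and we can find it or see that there is none.
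If both $w_1$ and $w_2$ are non-zero, at most one query to the word problem of $K$ therefore settles the question.
Otherwise no query is needed, since $M$ projects onto both factors.

Conversely, $a\in\Phi_0$ is trivial in $K$ if and only if the elements $(1,1)$ and $(1,a)$ of $L$ are conjugate in $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degrees}]
The conjugacy problem of a finitely generated group with solvable word problem is recursively enumerable.
Conversely, every recursively enumerable degree is the degree of the word problem of a finitely presented group $K$; see~\cite{Boone,Clapham}.
Apply Lemma~\ref{lem:input} to $K$, and Theorem~\ref{thm:B} to the resulting group $G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bartholdi}
L.~Bartholdi, \emph{Endomorphic presentations of branch groups}, J. Algebra \textbf{268} (2003), 419--443.

\bibitem{BGS}
L.~Bartholdi, R.~I. Grigorchuk, and Z.~\v{S}uni\'k, \emph{Branch groups}, Handbook of algebra, Vol.~3, North-Holland, 2003, 989--1112.

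\bibitem{BM}
L.~Bartholdi and I.~Mitrofanov, \emph{The word and order problems for self-similar and automata groups}, Groups Geom. Dyn. \textbf{14} (2020), 705--728.

\bibitem{BS}
A.~Bishop and E.~Schesler, \emph{A branch group with unsolvable conjugacy problem}, arXiv:2509.12161.

\bibitem{BMV}
O.~Bogopolski, A.~Martino, and E.~Ventura, \emph{Orbit decidability and the conjugacy problem for some extensions of groups}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2003--2036.

\bibitem{Boone}
W.~W. Boone, \emph{Word problems and recursively enumerable degrees of unsolvability. A sequel on finitely presented groups}, Ann. of Math. \textbf{84} (1966), 49--84.

\bibitem{Clapham}
C.~R.~J. Clapham, \emph{Finitely presented groups with word problems of arbitrary degrees of insolubility}, Proc. London Math. Soc. \textbf{14} (1964), 633--676.

\bibitem{Conway}
J.~H. Conway, \emph{Unpredictable iterations}, Proceedings of the 1972 Number Theory Conference, Univ. Colorado, Boulder, 1972, 49--52.

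\bibitem{Darbinyan}
A.~Darbinyan, \emph{Groups with decidable word problem that do not embed in groups with decidable conjugacy problem}, Invent. Math. \textbf{224} (2021), 987--997.

\bibitem{Gillibert}
P.~Gillibert, \emph{An automaton group with undecidable order and Engel problems}, J. Algebra \textbf{497} (2018), 363--392.

\bibitem{Grigorchuk}
R.~I. Grigorchuk, \emph{Just infinite branch groups}, New horizons in pro-$p$ groups, Birkh\"auser, 2000, 121--179.

\bibitem{GW}
R.~I. Grigorchuk and J.~S. Wilson, \emph{The conjugacy problem for certain branch groups}, Proc. Steklov Inst. Math. \textbf{231} (2000), 204--219.

\bibitem{KS}
S.~Kionke and E.~Schesler, \emph{Realising residually finite groups as subgroups of branch groups}, Bull. Lond. Math. Soc. \textbf{56} (2024).

\bibitem{Leonov}
Yu.~G. Leonov, \emph{The conjugacy problem in a class of $2$-groups}, Mat. Zametki \textbf{64} (1998), 573--583.

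\bibitem{Mihailova}
K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem{Minsky}
M.~L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{Nekrashevych}
V.~Nekrashevych, \emph{Self-similar groups}, Math. Surveys Monogr. 117, Amer. Math. Soc., 2005.

\bibitem{OS}
A.~Yu. Olshanskii and M.~V. Sapir, \emph{The conjugacy problem and Higman embeddings}, Mem. Amer. Math. Soc. \textbf{170} (2004), no.~804.

\bibitem{Rauzy}
E.~Rauzy, \emph{Obstruction to a Higman embedding theorem for residually finite groups with solvable word problem}, J. Group Theory \textbf{24} (2021); arXiv:2002.02540.

\bibitem{Rozhkov}
A.~V. Rozhkov, \emph{The conjugacy problem in an automorphism group of an infinite tree}, Mat. Zametki \textbf{64} (1998), 592--597.

\bibitem{Segal}
D.~Segal, \emph{The finite images of finitely generated groups}, Proc. London Math. Soc. \textbf{82} (2001), 597--613.

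\bibitem{Steinberg}
R.~Steinberg, \emph{Generators, relations and coverings of algebraic groups, II}, J. Algebra \textbf{71} (1981), 527--543.

\bibitem{SV}
Z.~\v{S}uni\'c and E.~Ventura, \emph{The conjugacy problem in automaton groups is not solvable}, J. Algebra \textbf{364} (2012), 148--154.

\bibitem{WZ}
J.~S. Wilson and P.~A. Zalesskii, \emph{Conjugacy separability of certain torsion groups}, Arch. Math. \textbf{68} (1997), 441--449.

\end{thebibliography}

\end{document}
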